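\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\db}{\bar\partial}

\title{Closable moment forms and polynomial approximation\\ in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Berg and Szwarc proved that the Hankel form of an indeterminate Hamburger moment
sequence is closable. We determine the structure behind this result for every
measure $M$ in the complex plane with finite moments. For $1\le t<\infty$ the
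closure of the polynomials in $L^t(M)$ either consists of entire functions, or it
splits into a full $L^t$-space and spaces of holomorphic functions on simply
connected domains. This removes the assumption of compact support from Thomson's
theorem. It follows that the classical one-point test for determinacy is valid in
two dimensions: if the complex orthonormal polynomials fail to be square summable
at a single point, then $M$ is determinate. We also classify the closable moment
forms in the plane.
\end{abstract}

\section{Introduction}

In \cite{BS} Berg and Szwarc study when the Hankel form of a measure on the real
line is closable in $\ell^2$. Yafaev \cite{Y1} had shown that this is so if the
measure is concentrated on $(-1,1)$. By the corrected version of his paper there
is no other possibility under Carleman's condition. Berg and Szwarc found two
further classes, the indeterminate measures and the measures with finite index of
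determinacy. For Toeplitz forms, which come from measures on the unit circle, the
criterion is absolute continuity, see \cite{Y2}. We shall prove a structure
theorem for measures in the plane which explains where these classes come from,
and which also gives a determinacy criterion in two dimensions.

Let $\mathcal M^*$ be the set of positive measures $M$ on $\C$ for which all the
moments
\begin{equation}\label{eq:mom}
q_{j,k}=\int z^j\bar z^k\,dM(z),\quad j,k=0,1,\ldots,
\end{equation}
exist. We call $M$ determinate if no other measure has these moments. This is
the moment problem on $\R^2$. On the space $\mathcal D\subset\ell^2$ of finitely
supported sequences we put
\begin{equation}\label{eq:form}
Ag(z)=\sum_{j\ge0}g_jz^j,\qquad
q[g,g]=\sum_{j,k\ge0}q_{j,k}\,g_j\overline{g_k}=\|Ag\|^2_{L^2(M)}.
\end{equation}
The moment form $q$ is closable if and only if $A$ is closable as an operator
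from $\ell^2$ to $L^2(M)$. It is a Hankel form if $M$ lives on $\R$, and a
Toeplitz form if $M$ lives on the boundary $\T$ of the unit disc $\D$. We write
$m$ for normalized arc length on $\T$, and $\rho(z)=(1+|z|^2)^{1/2}$.

For $1\le t<\infty$ let $\PP^t(M)$ be the closure of $\C[z]$ in $L^t(M)$. A point
$\la$ is a \emph{bounded point evaluation} if $|p(\la)|\le c\|p\|_{L^t(M)}$ for
all $p\in\C[z]$. Let $\Om^t(M)$ be the open set of points such that this holds
with one constant throughout a neighbourhood. By the maximum principle the
components of $\Om^t(M)$ are simply connected. If polynomials converge to $f$ in
$L^t(M)$, they converge locally uniformly in $\Om^t(M)$ to a holomorphic function
$\hat f$, and $f=\hat f$ holds $M$-a.e.\ in $\Om^t(M)$. In particular,
$\PP^t(M)$ is a space of entire functions when $\Om^t(M)=\C$.

For compact support the space $\PP^t(M)$ is described by the following theorem
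of Thomson \cite{Th}, see also \cite[Chapter VIII]{Co}.

\begin{thm}[Thomson]\label{thm:Th}
Let $N$ be a finite positive measure with compact support and let
$1\le t<\infty$. There is a Borel partition of $\supp(N)$ such that the
restrictions $N_0,N_1,\ldots$ of $N$ to its pieces satisfy
$$
\PP^t(N)=L^t(N_0)\oplus\bigoplus_{i\ge1}\PP^t(N_i).
$$
For $i\ge1$ the set $U_i=\Om^t(N_i)$ is a simply connected domain, and
$f\mapsto\hat f$ is an isometric isomorphism and a weak$^*$ homeomorphism of
$\PP^t(N_i)\cap L^\infty(N_i)$ onto $H^\infty(U_i)$.
\end{thm}

For unbounded support a new phenomenon appears. If $M$ is an N-extremal solution
of an indeterminate Hamburger moment problem, then $\PP^2(M)=L^2(M)$ although
$\Om^2(M)=\C$. Our main result says that spaces of entire functions are the only
exception.

\begin{thm}\label{thm:main}
Let $M\in\mathcal M^*$ and $1\le t<\infty$, and assume that $\Om=\Om^t(M)$ is not
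the whole plane. Let $\Om_1,\Om_2,\ldots$ be its components, of which there may
be none. There is a Borel partition $\Delta_0,\Delta_1,\ldots$ of $\C$, with
$\Om_i\subset\Delta_i\subset\overline{\Om_i}$ for $i\ge1$, such that the
following hold for the restrictions $M_i=M|\Delta_i$.
\begin{enumerate}
\item[(i)] $\PP^t(M)=L^t(M_0)\oplus\bigoplus_{i\ge1}\PP^t(M_i)$.
\item[(ii)] For $i\ge1$ we have $\Om^t(M_i)=\Om_i$, and $f\mapsto\hat f$ is
one-to-one on $\PP^t(M_i)$. The bounded functions in $\PP^t(M_i)$ are dense and
act as multipliers. They form an algebra which $f\mapsto\hat f$ maps
isometrically onto $H^\infty(\Om_i)$.
\item[(iii)] Let $\psi_i:\D\to\Om_i$ be a conformal map, extended to $\T$ by
radial limits. Then $M_i$ is the image under $\psi_i$ of a measure $N_i$ on
$\overline\D$ with $N_i|\T\ll m$, and $f\mapsto f\circ\psi_i$ is an isometry of
$\PP^t(M_i)$ onto $\PP^t(N_i)$. In particular $M_i|\partial\Om_i$ is absolutely
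continuous with respect to harmonic measure for $\Om_i$.
\item[(iv)] $\PP^t(\rho^tM)=\{f\in\PP^t(M): zf\in L^t(M)\}$.
\item[(v)] A point outside $\Om$ is a bounded point evaluation if and only if it
is a mass point of $M$.
\end{enumerate}
\end{thm}

If $M$ has infinite support, let $P_n\in\C[z]$ be the orthonormal polynomials of
$M$. The bounded point evaluations for $t=2$ are the points where
\begin{equation}\label{eq:K}
K(z)=\sum_{n=0}^\infty|P_n(z)|^2
\end{equation}
is finite. Only the polynomials in $z$ enter here, not those in $z$ and $\bar z$.

\begin{thm}\label{thm:det}
Let $M\in\mathcal M^*$ have infinite support, and assume $K(z_0)=\infty$ for one
point $z_0\in\C$. Then $\C[z,\bar z]$ is dense in $L^2(\rho^2M)$, and $M$ is
determinate.

For every indeterminate measure in the plane, $K$ is locally bounded in $\C$, the
operator $A$ is closable, and the eigenvalues of the matrices
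$(q_{j,k})_{j,k\le n}$ have a positive lower bound independent of $n$.
\end{thm}

The point $z_0$ may belong to the support, which may be all of $\C$. On the real
line the determinacy test is classical, the closability is the theorem of Berg
and Szwarc, and the eigenvalue bound is due to Berg, Chen and Ismail \cite{BCI}.
In the plane the test is not necessary for determinacy, since the Gaussian
measure is determinate and has $K(z)=ce^{|z|^2}$.

The set $\Om^2(M+m)$ always contains $\D$. Let $G$ be its component containing
$\D$. If $G\neq\C$, let $\Delta$ be the Borel set, $G\subset\Delta\subset\overline
G$, which Theorem~\ref{thm:main} attaches to $G$ for the measure $M+m$.

\begin{thm}\label{thm:clos}
Let $M\in\mathcal M^*$. The operator $A$ is closable if and only if one of the
following three mutually exclusive conditions holds.
\begin{enumerate}
\item[(a)] $\Om^2(M)=\C$.
\item[(b)] $\Om^2(M)\ne\C$, but $\Om^2(\rho^{2k}M)=\C$ for some $k\ge1$. Such a
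measure has discrete support, and $\C[z]$ is dense in $L^2(M)$.
\item[(c)] $G\ne\C$ and $M$ is concentrated on $\Delta$. In this case
$M|\partial G$ is absolutely continuous with respect to harmonic measure for $G$.
\end{enumerate}
We have $G=\C$ precisely in the cases (a) and (b). If $G\neq\C$, then the largest
closable form dominated by $q$ is the moment form of $M|\Delta$.
\end{thm}

The last statement identifies the regular part of $q$ in the sense of Simon
\cite{Si}. The theorem decides closability in terms of $G$ alone when
$M(\partial G)=0$. We do not give an explicit description of
$\Delta\cap\partial G$ in general.

We add some background and comment on earlier work. For a measure on $\R$ the set
$\Om^2(M)$ is $\C$ in the indeterminate case and empty in the determinate case,
see \cite{Ak}. A determinate measure on $\R$ has finite index of determinacy if
$(1+x^2)^kM$ is indeterminate for some $k$, see \cite{BD}. Thus (a) and (b) are
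the planar versions of the two classes in \cite{BS}, and Yafaev's closable Hankel
and Toeplitz forms belong to (c) with $G=\D$. For determinate measures on $\R$,
part (iv) of Theorem~\ref{thm:main} is M.~Riesz's density theorem. For density in
$L^t$ on the line see \cite{BC}, and for closability of multiplicative Hankel
forms see \cite{MLZ}.

Multiplication by $z$ on $\C[z]\subset\PP^2(M)$ is the model of an unbounded
cyclic subnormal operator, cf.\ \cite{SS}. If $\Om^2(M)\ne\C$, then
Theorem~\ref{thm:main} exhibits its closure as the orthogonal sum of a normal
operator and of univalent functions of cyclic subnormal contractions. Weighted
approximation on unbounded sets is a classical subject, see \cite{Me}. Other
determinacy criteria in several variables can be found in \cite{F,PS}. The recent
preprint \cite{St} on Stein curves also points to the N-extremal measures as an
obstruction for unbounded support.

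We use Theorem~\ref{thm:Th} as a black box. Cauchy transforms of annihilating
measures, and their products with bounded holomorphic functions, are tools of the
compact theory, see \cite{Co,Th}. Cutting off such a transform is Bishop's
localization device, see \cite[Chapter II]{Ga}. The mere existence of a bounded
point evaluation when the polynomials are not dense is also accessible to the
local methods of \cite{ARS,Br}, and we claim no priority for it. The main new step
is Lemma~\ref{lem:loc}, which replaces $M$ by a compactly supported measure without
creating new point evaluations.

\section{Proofs}

Fix $1\le t<\infty$ with conjugate exponent $t'$. Let $\sigma$ be area measure and
$D_R=\{|z|<R\}$. The letter $p$ always denotes a polynomial in $z$, and $c$
denotes constants which do not depend on $p$. A function defined on an open set is
extended by $0$ to the rest of the plane.

\begin{lem}\label{lem:theta}
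Let $U\neq\C$ be a simply connected domain and let $u$ be holomorphic and
one-to-one on $U$. There are zero-free functions $\theta_n\in H^\infty(U)$ with
$|\theta_n|\le1$, $|u\theta_n|\le n$ and $\theta_n\to1$ pointwise.
\end{lem}

\begin{proof}
By conformal invariance we may assume $U=\D$. Then $u\in H^{1/4}$ by
\cite[Theorem 3.16]{Du}, so $\log|u|$ is dominated by the Poisson integral of its
boundary values. Let $\theta_n$ be the outer function with $\theta_n(0)>0$ and
boundary modulus $\min(1,n/|u|)$. The two bounds follow, and $\theta_n\to1$ by
dominated convergence.
\end{proof}

For a complex Radon measure $\tau$ with $\int\rho^{-1}d|\tau|<\infty$ we put
$$
C\tau(\la)=\int\frac{d\tau(z)}{z-\la}.
$$
Because of the estimates
\begin{equation}\label{eq:area}
\int_{D_R}\frac{d\sigma(\la)}{|z-\la|}\le 2\pi R,\qquad
\int_{D_R}\frac{d\sigma(\la)}{|z-\la|}\le\frac{c_R}{\rho(z)},
\end{equation}
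the integral converges absolutely $\sigma$-a.e.\ and is locally integrable. In the
sense of distributions $\db\,C\tau=-\pi\tau$, so $C\tau$ determines $\tau$.
Identities between Cauchy transforms are understood $\sigma$-a.e.

Let $M\in\mathcal M^*$ and $\Om=\Om^t(M)$. We work with the space
$$
\NN=\Big\{g:\ g/\rho\in L^{t'}(M),\ \int pg\,dM=0\ \text{ for all } p\Big\}.
$$
For the pairing $\int fg\,dM$ it is the annihilator of $\PP^t(\rho^tM)$, while
$\NN\cap L^{t'}(M)$ is the annihilator of $\PP^t(M)$. Write $C_g=C(gM)$. Since
$(p(z)-p(\la))/(z-\la)$ is a polynomial in $z$, we have
\begin{equation}\label{eq:pC}
C_{pg}=pC_g,\quad g\in\NN.
\end{equation}
By \eqref{eq:area} and H\"older's inequality, $f\mapsto C_{fg}$ is continuous from
$L^t(M)$ to $L^1_{\rm loc}(\sigma)$. Passing to the limit in \eqref{eq:pC}, we get
for $f\in\PP^t(M)$ and $g\in\NN$
\begin{equation}\label{eq:fC}
C_{fg}=\hat fC_g\ \text{ on }\Om,\qquad C_{fg}=0\ \text{ on }\{C_g=0\}.
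\end{equation}

The next lemma contains all that we need from Thomson's theorem.

\begin{lem}\label{lem:comp}
Let $N$ have compact support, let $h\in L^{t'}(N)$ annihilate $\C[z]$, and let
$W\supset\Om^t(N)$ be open. Then $C(hN)=0$ outside $W$. For each
$\phi\in H^\infty(W)$ there is $f\in L^\infty(N)$ with
$\|f\|_\infty\le\|\phi\|_\infty$ and $C(fhN)=\phi\,C(hN)$.
\end{lem}

\begin{proof}
Decompose $N$ as in Theorem~\ref{thm:Th}. Then $hN_0=0$, and $hN_i$ annihilates
$\PP^t(N_i)$ for $i\ge1$. The domains $U_i$ are bounded and contained in $W$.

Let $\la\notin U_i$ be a point where $C(hN_i)$ converges absolutely, and apply
Lemma~\ref{lem:theta} to $u=1/(z-\la)$ on $U_i$. Choose bounded
$F_n\in\PP^t(N_i)$ with $\hat F_n=u\theta_n$. The bounded functions
$(z-\la)F_n\in\PP^t(N_i)$ correspond to $\theta_n$, so they tend weak$^*$ to $1$.
Hence
$$
C(hN_i)(\la)=\lim_{n\to\infty}\int(z-\la)F_n\,\frac{h}{z-\la}\,dN_i
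=\lim_{n\to\infty}\int F_nh\,dN_i=0.
$$
Thus $C(hN_i)=0$ outside $U_i$.

Next choose $f_i\in\PP^t(N_i)$ with $\hat f_i=\phi|U_i$ and
$\|f_i\|_\infty\le\|\phi\|_\infty$. By \eqref{eq:fC} for the measure $N_i$ we have
$C(f_ihN_i)=\phi\,C(hN_i)$ in the whole plane. Both assertions follow by summing
over $i$ in $L^1_{\rm loc}(\sigma)$, with $f$ equal to $f_i$ on the $i$'th piece.
\end{proof}

\begin{lem}\label{lem:loc}
Let $g\in\NN$ and $R>0$. There exist a finite positive measure $N$ with compact
support and a function $h\in L^{t'}(N)$ annihilating $\C[z]$ such that
$$
\Om^t(N)\subset\Om,\qquad\text{and}\qquad hN=gM,\quad C(hN)=C_g\quad\text{in }D_R.
$$
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function with compact support $E$ and $\chi=1$ on $D_R$.
Consider the measure
$$
\tau=-\frac1\pi\,\db(\chi C_g)=\chi gM-\frac1\pi(\db\chi)\,C_g\,\sigma .
$$
It is $\db$ of a compactly supported function, so it annihilates $\C[z]$.
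Furthermore $C\tau=\chi C_g$, since the difference is entire and vanishes at
infinity. In $D_R$ we therefore have $\tau=gM$ and $C\tau=C_g$.

Put $v=1$ if $t=1$, and otherwise
$$
v(\la)=1+\int\Big|\frac{g(z)}{\rho(z)}\Big|^{t'}\frac{\rho(z)\,dM(z)}{|z-\la|}.
$$
By \eqref{eq:area} the function $v$ is locally integrable. We use \eqref{eq:pC}
and H\"older's inequality for the measure $\rho\,dM/|z-\la|$ to get
$$
|p(\la)C_g(\la)|^t\le c\,v(\la)^{t-1}\int|p(z)|^t\,\frac{\rho(z)\,dM(z)}{|z-\la|}.
$$
Divide by $v^{t-1}$ and integrate over $E$, using \eqref{eq:area} once more. This
shows that the measure
$$
N=\big(M+|C_g|^t\,v^{1-t}\sigma\big)\big|E
$$
satisfies $\|p\|_{L^t(N)}\le c\|p\|_{L^t(M)}$. Hence $N$ is finite and
$\Om^t(N)\subset\Om$.

For a bounded Borel function $F$, H\"older's inequality gives
$$
\int_E|Fg|\,dM\le c\|F\|_{L^t(N)},\qquad
\int_E|FC_g|\,d\sigma\le\|F\|_{L^t(N)}\Big(\int_Ev\,d\sigma\Big)^{1/t'},
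$$
where the last factor is $1$ if $t=1$. So $\tau$ defines a bounded functional on
$L^t(N)$, that is, $\tau=hN$ with $h\in L^{t'}(N)$.
\end{proof}

Since $M$ is finite, there is a Borel set $\Delta_0$, maximal up to $M$-null sets,
on which every $g\in\NN$ vanishes a.e. Its complement is covered, up to a null
set, by countably many sets $\{g\neq0\}$ with $g\in\NN$.

\begin{lem}\label{lem:mult}
(a) For each $g\in\NN$ we have $C_g=0$ outside $\Om$. For each component $\Om_i$
there is $g\in\NN$ such that $C_g\ne0$ on a subset of $\Om_i$ of positive area.

(b) For each $\phi\in H^\infty(\Om)$ there is a unique $\tilde\phi\in L^\infty(M)$
vanishing on $\Delta_0$ such that
\begin{equation}\label{eq:mult}
\tilde\phi g\in\NN,\qquad C_{\tilde\phi g}=\phi\,C_g\qquad\text{for all }g\in\NN.
\end{equation}
Moreover $\|\tilde\phi\|_\infty\le\|\phi\|_\infty$.
\end{lem}

\begin{proof}
(a) The first statement follows from Lemmas~\ref{lem:loc} and \ref{lem:comp} with
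$W=\Om$, because $R$ is arbitrary. For the second, take $\la\in\Om_i$ with
$M(\{\la\})=0$ and $k\in L^{t'}(M)$ with $p(\la)=\int pk\,dM$. Then
$g=(z-\la)k\in\NN$. If $C_g$ vanished a.e.\ in $\Om_i$, then $gM$ would have no
mass in $\Om_i$, and $C_g$ would be continuous there. This is impossible since
$C_g(\la)=\int k\,dM=1$.

(b) Assume $\|\phi\|_\infty\le1$ and fix $g\in\NN$. By the same two lemmas, in
$D_R$ we have $\phi C_g=C(fhN)$ with $|f|\le1$ and $hN=gM$. As $R$ is arbitrary,
\begin{equation}\label{eq:T}
-\frac1\pi\,\db(\phi C_g)=(Tg)M\quad\text{in }\C,\qquad |Tg|\le|g|,
\end{equation}
for a function $Tg$ which depends linearly on $g$.

We show that $Tg\in\NN$. Let $\chi$ be smooth, equal to $1$ on $D_1$ and
supported in $D_2$, and put $\chi_R(z)=\chi(z/R)$. Then $\db\chi_R$ is $O(1/R)$
and vanishes for $|\la|<R$. By \eqref{eq:T}, \eqref{eq:pC} and \eqref{eq:area},
$$
\Big|\int p\chi_R\,Tg\,dM\Big|
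=\frac1\pi\Big|\int\phi\,pC_g\,\db\chi_R\,d\sigma\Big|
\le\frac c{R^2}\int_{D_{2R}}|C_{zpg}|\,d\sigma\le\frac cR\int|zpg|\,dM .
$$
Letting $R\to\infty$ we get $\int p\,Tg\,dM=0$. By \eqref{eq:T} and Weyl's lemma,
$C_{Tg}-\phi C_g$ is an entire function. The integral of its modulus over $D_R$ is
$O(R)$ by \eqref{eq:area}, so it vanishes identically.

It remains to see that $T$ is a multiplication. For $g_1,g_2\in\NN$ we have
$$
|Tg_1-a\,Tg_2|\le|g_1-ag_2|\quad M\text{-a.e.}
$$
Outside a single null set this holds for a countable dense set of numbers $a$, and
hence for all $a\in\C$. At a point where $g_2\ne0$ we choose $a=g_1/g_2$ and find
$Tg_1=g_1\,Tg_2/g_2$. The quotients $Tg/g$ therefore fit together to a function
$\tilde\phi$ on $\C\setminus\Delta_0$ with $|\tilde\phi|\le1$. It is unique because
a measure is determined by its Cauchy transform.
\end{proof}

\medskip
{\it Proof of Theorem~\ref{thm:main}}

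Write $\PP=\PP^t(M)$ and $M_0=M|\Delta_0$. We first record four properties of the
map $\phi\mapsto\tilde\phi$.

\smallskip
(P1) {\it The map is linear and multiplicative, and it takes $1_\Om$ to
$1_{\C\setminus\Delta_0}$. If $\phi$ and $p\phi$ are bounded, then
$\widetilde{p\phi}=p\tilde\phi$.}

This follows from \eqref{eq:mult}, Lemma~\ref{lem:mult}(a) and \eqref{eq:pC},
since Cauchy transforms determine measures.

\smallskip
(P2) {\it If $\phi_n\to\phi$ pointwise and boundedly, then
$\tilde\phi_n\to\tilde\phi$ weak$^*$ in $L^\infty(M)$.}

For a test function $\eta$ and $g\in\NN$ we have
$\int\tilde\phi_n\eta g\,dM=\pi^{-1}\int\phi_nC_g\,\db\eta\,d\sigma$, and this
converges to $\int\tilde\phi\eta g\,dM$. The functions $\eta g$ span a dense
subspace of $L^1(M|\C\setminus\Delta_0)$.

\smallskip
(P3) {\it We have $L^t(M_0)\subset\PP$. If $f\in\PP$, then $\tilde\phi f\in\PP$
and $(\tilde\phi f)^\wedge=\phi\hat f$.}

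The annihilator $\NN\cap L^{t'}(M)$ of $\PP$ vanishes on $\Delta_0$ and is
invariant under $\tilde\phi$, which gives the two inclusions. For $g\in\NN$ we
apply \eqref{eq:fC} to $g$ and to $\tilde\phi g$, and obtain on $\Om$
$$
(\tilde\phi f)^\wedge\,C_g=C_{\tilde\phi fg}=\hat f\,C_{\tilde\phi g}
=\phi\hat f\,C_g .
$$
By Lemma~\ref{lem:mult}(a) the holomorphic functions $(\tilde\phi f)^\wedge$ and
$\phi\hat f$ agree on every component.

\smallskip
(P4) {\it If $f\in\PP$ and $\hat f=0$, then $f=0$ a.e.\ outside $\Delta_0$.}

By \eqref{eq:fC} and Lemma~\ref{lem:mult}(a) we have $C_{fg}=0$, hence $fg=0$, for
all $g\in\NN$.

\smallskip
(i) Let $e_i=\widetilde{1_{\Om_i}}$. By (P1) and (P2) the $e_i$ are indicator
functions of essentially disjoint sets, and their sum is
$1_{\C\setminus\Delta_0}$. By (P3) we have $e_i\in\PP$ and $\hat e_i=1_{\Om_i}$,
so $e_i=1_{\Om_i}$ a.e.\ in $\Om$. By \eqref{eq:T} the measures $e_igM$, $g\in\NN$,
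are supported in $\overline{\Om_i}$, so $e_i=0$ a.e.\ outside $\overline{\Om_i}$.
After changes on null sets we thus have a partition of the required kind with
$e_i=1_{\Delta_i}$. Multiplication by $e_i$ is a projection in $\PP$ with range
$\PP^t(M_i)$, and (i) follows from (P3).

\smallskip
(ii) Since $(e_ip)^\wedge=p$ on $\Om_i$, we have
$\Om_i\subset\Om^t(M_i)\subset\Om$. If $j\ne i$, polynomials converging to $e_j$
in $L^t(M)$ tend to $1$ on $\Om_j$ and to $0$ in $L^t(M_i)$. Hence
$\Om^t(M_i)=\Om_i$. For $f=e_if\in\PP$ the function $\hat f$ vanishes outside
$\Om_i$, so (P4) gives the injectivity.

Now we use the assumption $\Om\neq\C$. Take $\theta_n$ from Lemma~\ref{lem:theta}
with $U=\Om_i$ and $u=z$. Given $p$, fix $k>\deg p$. Then $\phi_n=p\theta_n^k$ is
bounded, $\tilde\phi_n=p\,\tilde\theta_n^k$ by (P1), and
$\tilde\theta_n^k\to e_i$ weak$^*$ by (P2). Let $f\in\PP^t(M_i)$ be bounded. The
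functions $\tilde\phi_nf\in\PP$ converge weakly in $L^t(M)$ to $pf$. By (P3) it
follows that $pf\in\PP$ and $(pf)^\wedge=p\hat f$. The choice $f=e_i$ shows that
the bounded elements are weakly dense, and hence dense, in $\PP^t(M_i)$.

Approximating $F\in\PP$ by polynomials we get $Ff\in\PP$ and
$(Ff)^\wedge=\hat F\hat f$. In particular, for $\la\in\Om_i$,
$$
|\hat f(\la)|^n=|(f^n)^\wedge(\la)|\le c\,\|f\|_\infty^n,\quad n\ge1,
$$
so $\|\hat f\|_\infty\le\|f\|_\infty$. By (P3) and the injectivity, the
contractions $f\mapsto\hat f$ and $\phi\mapsto\tilde\phi$ are inverse to each
other. This proves (ii).

\smallskip
(iii) Write $\psi=\psi_i$, let $\varphi:\Om_i\to\D$ be its inverse and put
$w=\tilde\varphi$. Let $N_i$ be the image of $M_i$ under $w$. It is a measure on
$\overline\D$. By (P1) and uniform approximation,
\begin{equation}\label{eq:comp}
\widetilde{F\circ\varphi}=F\circ w\quad M_i\text{-a.e.}
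\end{equation}
for $F$ in the disc algebra. If $E\subset\T$ is compact and $m(E)=0$, then by
Fatou's theorem there is such an $F$ with $F=1$ on $E$ and $|F|<1$ elsewhere. By
(P2) we have $N_i(E)=\lim\int F^n\,dN_i=0$. Hence $N_i|\T\ll m$.

So $\psi$ and all $F\in H^\infty(\D)$ are defined $N_i$-a.e. Using the dilations
$F(r\,\cdot)$ and (P2), we see that $F\in\PP^t(N_i)$ and that \eqref{eq:comp} holds
for these $F$. Let $F=\theta_1\circ\psi$ with $\theta_1$ as in (ii). Applying
\eqref{eq:comp} to $F$ and to $\psi F$, we may write the identity
$\widetilde{z\theta_1}=z\tilde\theta_1$ as $(\psi F)\circ w=z\,(F\circ w)$. Since
$F\neq0$ holds $N_i$-a.e., we get
\begin{equation}\label{eq:z}
z=\psi(w(z))\quad M_i\text{-a.e.}
\end{equation}
Thus $M_i$ is the image of $N_i$ under $\psi$. The isometry $F\mapsto F\circ w$
maps $\PP^t(N_i)$ onto a closed subspace of $\PP^t(M_i)$ which contains all
bounded elements, so it is onto. By \eqref{eq:z} its inverse is
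$f\mapsto f\circ\psi$. The last assertion holds because harmonic measure at
$\psi(0)$ is the image of $m$ under $\psi$.

\smallskip
(iv) The inclusion $\subset$ is clear. Conversely, let $f\in\PP$ with
$zf\in L^t(M)$, and let $g\in\NN$. Then $fg\in L^1(M)$. With $\theta_n$ as in (ii)
the function $z\tilde\theta_n$ is bounded by (P1), so
$\tilde\theta_ng\in\NN\cap L^{t'}(M)$. Therefore
$$
\int_{\Delta_i}fg\,dM=\lim_{n\to\infty}\int f\,\tilde\theta_ng\,dM=0,\quad i\ge1.
$$
Since $g=0$ on $\Delta_0$, we get $\int fg\,dM=0$. Hence $f\in\PP^t(\rho^tM)$ by
the Hahn--Banach theorem.

\smallskip
(v) Mass points are clearly bounded point evaluations. Suppose that
$\la\notin\Om$, that $M(\{\la\})=0$ and that $p(\la)=\int pk\,dM$ with
$k\in L^{t'}(M)$. Then $g=(z-\la)k\in\NN$, so $k=0$ a.e.\ on $\Delta_0$. Apply
Lemma~\ref{lem:theta} on $\Om_i$ with $u=1/(z-\la)$. By (P1), (P2) and
\eqref{eq:mult},
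$$
\int_{\Delta_i}k\,dM=\lim_{n\to\infty}\int\tilde\theta_nk\,dM
=\lim_{n\to\infty}\int\widetilde{u\theta_n}\,g\,dM=0 .
$$
Summing over $i$ contradicts $\int k\,dM=1$. $\quad\square$

\medskip
From now on $t=2$ in this section. The sets $\Om^2(\rho^{2k}M)$ increase with $k$.

\begin{lem}\label{lem:weight}
Assume that $\Om^2(M)\neq\C$ and that $\Om^2(\rho^{2k}M)=\C$ for some $k\ge1$.
Then $\Om^2(M)=\emptyset$, the space $\C[z]$ is dense in $L^2(M)$, and $\supp(M)$
is discrete.
\end{lem}

\begin{proof}
Take the least such $k$ and put $M'=\rho^{2k-2}M$, so that Theorem~\ref{thm:main}
applies to $M'$. Suppose that $\Om^2(M')$ has a component $U$. Composing a
Blaschke product with a conformal map, we find a non-zero $\phi\in H^\infty(U)$
whose zeros accumulate at a finite boundary point of $U$. By (ii) we have
$\phi=\hat f$ on $U$ for a bounded $f\in\PP^2(M')$, and $f\in\PP^2(\rho^2M')$ by
(iv). Then $\phi$ extends to an entire function, which is absurd.

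Hence $\Om^2(M')$ and $\Om^2(M)$ are empty, and $\PP^2(M)=L^2(M)$ by (i). By (i)
and (iv), $L^2(\rho^2M')=\PP^2(\rho^2M')$ is a space of entire functions. For
compact $E$, Montel's theorem now shows that the unit ball of $L^2(M|E)$ is
compact. So $M|E$ has finite support.
\end{proof}

\medskip
{\it Proof of Theorem~\ref{thm:det}}

We prove the density and the determinacy under the assumption $\Om^2(M)\ne\C$,
which holds if $K(z_0)=\infty$. If $\Om^2(M)$ is empty, then already $\C[z]$ is
dense in $L^2(\rho^2M)$ by (i) and (iv) of Theorem~\ref{thm:main}.

Assume that $\Om^2(M)$ is not empty. By Lemma~\ref{lem:weight},
Theorem~\ref{thm:main} applies to all the measures $\rho^{2k}M$. Repeated use of
(iv) shows that the set $\mathcal B$ of bounded functions in $\PP^2(M)$ is
contained in $\PP^2(\rho^{2k}M)$ for every $k$. Let $h/\rho\in L^2(M)$ and
$$
\int z^j\bar z^kh\,dM=0,\quad j,k\ge0 .
$$
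We must show that $h=0$. The functional $f\mapsto\int f\bar z^kh\,dM$ is continuous
on $L^2(\rho^{2k+2}M)$ and vanishes on $\C[z]$, so it vanishes on $\mathcal B$. For
fixed $f\in\mathcal B$ the map $F\mapsto\int f\overline Fh\,dM$ is continuous on
$L^2(\rho^2M)$, and we have just seen that it vanishes on $\C[z]$. Therefore
$$
\int f\overline Fh\,dM=0,\quad f,F\in\mathcal B .
$$
Taking $f\in L^\infty(M_0)$ and $F=1$, we get $h=0$ on $\Delta_0$. For $i\ge1$ take
$f=e_iw^j$ and $F=e_iw^k$ with $w$ as in \eqref{eq:z}. By the Stone--Weierstrass
theorem the image of the measure $hM_i$ under $w$ is zero. By \eqref{eq:z} this
gives $hM_i=0$. Thus $\C[z,\bar z]$ is dense in $L^2(\rho^2M)$.

By a theorem of Fuglede \cite{F}, a measure $M$ on $\R^d$ is determinate if the
polynomials in $x_1,\ldots,x_d$ are dense in $L^2((1+|x|^2)M)$. Hence $M$ is
determinate.

For indeterminate $M$ we conclude that $\Om^2(M)=\C$, which means that $K$ is
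locally bounded. The eigenvalue bound follows from
$$
\|g\|_{\ell^2}^2=\int|Ag|^2\,dm\le\Big(\sup_{\T}K\Big)\,q[g,g],\quad g\in\mathcal D.
$$
If $g^{(n)}\to0$ in $\ell^2$ and $Ag^{(n)}\to f$ in $L^2(M)$, then the entire
function $\hat f$ vanishes on $\D$. So $f=0$, and $A$ is closable. $\quad\square$

\begin{lem}\label{lem:pert}
If $N$ has compact support and $\Om^2(M+N)=\C$, then $\Om^2(\rho^{2k}M)=\C$ for
some $k\ge0$. Conversely, the latter condition implies $\Om^2(M+m)=\C$.
\end{lem}

\begin{proof}
Let $\supp(N)\subset D_R$ and $\|p\|_*=\max_{|z|\le2R}|p(z)|$. By assumption
$\|p\|_*\le c\|p\|_{L^2(M+N)}$. Applied to $z^kp$ this gives
$$
(2R)^k\|p\|_*\le c\|z^kp\|_{L^2(M)}+cR^k\|p\|_*
$$
with $c$ independent of $k$. For a fixed large $k$ the last term can be absorbed
on the left. Then $\|p\|_{L^2(M+N)}\le c\|p\|_{L^2(\rho^{2k}M)}$, and the first
statement follows.

For the converse write $p=p_0+z^kp_1$ with $\deg p_0<k$, and let
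$\|p\|_{L^2(M+m)}\le1$. The coefficients of $p_0$ are bounded by $1$, so
$\|z^kp_1\|_{L^2(M)}\le c$. Also $\|p_1\|_{L^2(m)}\le1$, so $|p_1|\le c$ on
$D_{1/2}$. Together these give $\|p_1\|_{L^2(\rho^{2k}M)}\le c$. Hence $p_1$, and
with it $p$, is bounded on each compact set by a constant independent of $p$.
\end{proof}

\medskip
{\it Proof of Theorem~\ref{thm:clos}}

Put $M^+=M+m$. Since $\|g\|_{\ell^2}^2+q[g,g]=\|Ag\|^2_{L^2(M^+)}$, the operator
$A$ is closable if and only if the space
$$
Z=\{F\in\PP^2(M^+):F=0\ \ m\text{-a.e.}\}
$$
is trivial. On $\T$ every $F\in\PP^2(M^+)$ is an $H^2$-function, whose Cauchy
integral in $\D$ is $\hat F$. Therefore $Z=\{F:\hat F=0\text{ on }G\}$.

By Lemma~\ref{lem:pert} we have $G=\C$ exactly in the cases (a) and (b), and then
$Z=\{0\}$. The additional statement in (b) is Lemma~\ref{lem:weight}.

Let $G\ne\C$. By Theorem~\ref{thm:main} for $M^+$, the space $Z$ consists of the
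functions in $\PP^2(M^+)$ which vanish on $\Delta$, and it contains
$1_{\C\setminus\Delta}$. In particular $m(\C\setminus\Delta)=0$. Moreover $Z=\{0\}$
if and only if $M(\C\setminus\Delta)=0$. The absolute continuity in (c) comes from
part (iii) of that theorem.

Let $q_\Delta$ be the moment form of $M|\Delta$. It is closable, since
$M|\Delta+m=M^+|\Delta$ and $F\mapsto\hat F$ is one-to-one on
$\PP^2(M^+|\Delta)$. Finally let $q'$ be a closable form on $\mathcal D$ with
$0\le q'\le q$, and let $g\in\mathcal D$. Choose $g^{(n)}\in\mathcal D$ with
$Ag^{(n)}\to1_\Delta Ag$ in $L^2(M^+)$. Then $g^{(n)}\to g$ in $\ell^2$. Closable
forms are lower semicontinuous on their domain, so
$$
q'[g,g]\le\liminf_{n\to\infty}q[g^{(n)},g^{(n)}]=q_\Delta[g,g].\quad\square
$$

\section{Additional results}

We begin with the planar form of the density criteria of M.~Riesz and Mergelyan.

\begin{thm}\label{thm:dense}
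Let $M\in\mathcal M^*$ and $1\le t<\infty$. Then $\C[z]$ is dense in $L^t(M)$ if
and only if the measure $\rho^{-t}M$ has no bounded point evaluations other than
its mass points.
\end{thm}

\begin{proof}
The space $\NN$ belonging to $\rho^{-t}M$ is the annihilator of $\C[z]$ in the dual
of $L^t(M)$. If it is non-trivial, then $\Om^t(\rho^{-t}M)$ is non-empty by
Lemma~\ref{lem:mult}(a), and so it contains points which are not mass points.
Conversely, if $k$ represents evaluation at a point $\la$ without mass, then
$(z-\la)k$ is a non-zero element of $\NN$.
\end{proof}

Answering a question of Berg, Yuditskii \cite{Yu} proved that a measure on $\R$
with infinite index of determinacy remains determinate when a compactly supported
measure is added. Here is a counterpart in the plane.

\begin{thm}\label{thm:stab}
Assume $\Om^2(\rho^{2k}M)\ne\C$ for all $k\ge0$. This holds if $\supp(M)$ is not
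discrete and $K(z_0)=\infty$ for one $z_0$. Then $M+N$ is determinate for every
finite positive measure $N$ with compact support.
\end{thm}

\begin{proof}
The second sentence follows from Lemma~\ref{lem:weight}. By Lemma~\ref{lem:pert}
we have $\Om^2(M+N)\ne\C$, and this is the assumption under which
Theorem~\ref{thm:det} was proved.
\end{proof}

The next example shows that Theorem~\ref{thm:main} cannot be improved by further
restrictions on $\Om$.

\begin{ex}\label{ex:all}
Every open set $U\neq\emptyset,\C$ with simply connected components equals
$\Om^t(M)$ for some $M\in\mathcal M^*$ concentrated on $U$.
\end{ex}

To see this, let $E_n$ be increasing compact subsets of $U$ with connected
complements, whose interiors exhaust $U$. Let the sequence $(a_n)$ run through a
countable dense subset of $\C\setminus U$, taking each value infinitely often. By
Runge's theorem there are polynomials $p_n$ with $|p_n|\le1$ on $E_n$ and
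$|p_n(a_n)|\ge n$. Put $M=\sum_{k\ge1}\varepsilon_k\,\sigma|E_k$, where the numbers
$\varepsilon_k>0$ satisfy
$$
\varepsilon_k\int_{E_k}\Big(\rho^k+\sum_{n<k}|p_n|^t\Big)\,d\sigma\le2^{-k}.
$$
Then $M\in\mathcal M^*$ and $\|p_n\|_{L^t(M)}\le1$. So no $a_n$ is a bounded point
evaluation, and $\Om^t(M)\subset U$. The mean value property gives the opposite
inclusion.

If $t=2$ and $U$ is a domain containing $\overline\D$, then $G=U$ and we are in
case (c) of Theorem~\ref{thm:clos}. For $U=\C\setminus[2,\infty)$ we get a measure
whose support is the whole plane and to which Theorem~\ref{thm:det} applies.

We finish by illustrating Theorem~\ref{thm:clos} on sums of Toeplitz and Hankel
forms. Here $G$ can be found by a classical one-dimensional argument.

\begin{ex}
Let $M=M'+M''\in\mathcal M^*$, where $M'$ is concentrated on $\T$ and $M''$ on
$\R\setminus\{\pm1\}$. If $M''$ is indeterminate or has finite index of
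determinacy, then $A$ is closable for every $M'$. Otherwise $A$ is closable if and
only if $M'\ll m$ and $M''$ is concentrated on $(-1,1)$.
\end{ex}

In the first case (a) or (b) holds, because $M\ge M''$. In the second case let $N$
be the sum of $m$, $M'$ and the mirror image of $M'$ in the real axis, and put
$L=M''+N$. By Lemma~\ref{lem:pert} we have $\Om^2(L)\ne\C$. We claim that
$\Om^2(L)\subset\D$.

If not, then by symmetry $\Om^2(L)$ contains a point $\la_0$ of the domain
$H=\{|z|>1,\ \im z>0\}$. Let $k\in L^2(L)$ represent evaluation at $\la_0$, and
let $g=(z-\la_0)k$. The function $C_g=C(gL)$ is holomorphic in $H$, and
$C_g(\la_0)=1$. It has finite nontangential limits at almost every real point with
$|x|>1$, and they are non-zero a.e.\ by the Luzin--Privalov theorem. So for almost
every $R>1$ the function $C_g$ is bounded away from zero on the upper half of the
circle $|\la|=R$. On this arc \eqref{eq:pC} gives
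$$
|\la^2-R^2|\,|p(\la)|=2R\,|\im\la|\,|p(\la)|\le c\,\|p\|_{L^2(L)},
$$
and by symmetry the same holds on the lower half. The maximum principle yields
$D_R\subset\Om^2(L)$ for arbitrarily large $R$, a contradiction.

Since $M+m\le L$, it follows that $G=\D$. The stated conditions are therefore
necessary by Theorem~\ref{thm:clos}. They are sufficient, because
$g^{(n)}\to0$ in $\ell^2$ implies that a subsequence of $Ag^{(n)}$ tends to $0$
everywhere in $\D$ and $m$-a.e.\ on $\T$.

\end{document}
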